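\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\bs}{\mathbf s}
\newcommand{\Gl}{G^{\mathrm{loc}}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{\bf Ramanujan threshold and edge universality of random regular digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $\lambda_2$ be the nontrivial eigenvalue of largest modulus of a uniformly random $d$-regular digraph on $N$ vertices. For all $2\le d\le N/2$, we prove that $|\lambda_2|$ has Gumbel fluctuations, and we deduce that
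\[
\P\big(|\lambda_2|\le\sqrt d\big)=\exp\bigg(-\frac{\sqrt N\,e^{-d^2/(2N)}}{\sqrt{8\pi}\,\log N}\bigg)+o(1)\,.
\]
The proportion of Ramanujan digraphs thus jumps from $0$ to $1$ at $d=(1+o(1))\sqrt{N\log N}$. For the same degrees, we prove that the local eigenvalue statistics at every point of the spectral edge are those of the Ginibre ensemble.
\end{abstract}

\section{Introduction}

We study the uniformly random $d$-regular digraph on $N$ vertices. Its adjacency matrix $X$ is uniform among the $N\times N$ matrices with entries in $\{0,1\}$ whose rows and columns all sum to $d$. Thus loops are allowed and multiple edges are not. We order the eigenvalues so that $d=\lambda_1\ge|\lambda_2|\ge\dots\ge|\lambda_N|$. The first one is trivial, with eigenvector $\mathbf e:=N^{-1/2}(1,\dots,1)^T$.

The ratio $|\lambda_2|/d$ is the asymptotic rate of convergence of the random walk on the digraph. A regular digraph is called \emph{Ramanujan} if $|\lambda_2|\le\sqrt d$; see the survey \cite{Par}. (Eigenvalues of modulus $d$ are usually exempted, which makes no difference below.) For undirected graphs, where the corresponding bound is $2\sqrt{d-1}$, much is known about how common this property is. For fixed $d$, Friedman \cite{Fri} proved that it typically holds up to an error $o(1)$, and Huang, McKenzie and Yau \cite{HMY} proved that it holds for about $69\%$ of the graphs. He \cite{He} proved that it holds for almost all graphs when $N^{2/3+o(1)}\le d\le N/2$.

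For digraphs the literature gives much coarser estimates. Coste \cite{Cos} proved $|\lambda_2|\le\sqrt d+o(1)$ for fixed $d$, and Coste, Lambert and Zhu \cite{CLZ} treated sums of a slowly growing number of permutation matrices. For polynomially large $d$, the bound $|\lambda_2|=O(\sqrt d)$ is due to Tikhomirov and Youssef \cite{TY}. First order lower bounds follow from the limiting spectral distribution, obtained for growing $d$ in \cite{Cook19,LLTTY} and for fixed $d$, in the loopless model, by He and Huang \cite{HH}. Recently, Bordenave and Zhu \cite{BZ} proved a lower bound for the configuration model, with any relative error much larger than $\log d\,\log\log N/\log N$. The Ramanujan property, however, is decided on the relative scale $N^{-1/2}$.

Our first result gives the law of $|\lambda_2|$ at every density. Set
\[
q:=\sqrt{d(N-d)/N}\,,\qquad N_*:=\frac{N}{1-q^{-2}}\,,\qquad \gamma:=\log N_*-2\log\log N_*-\log 2\pi\,.
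\]

\begin{theorem}\label{thm:gumbel}
Let $d=d(N)$ satisfy $2\le d\le N/2$. For every fixed $y\in\mathbb R$,
\[
\lim_{N\to\infty}\P\bigg(\frac{|\lambda_2|}{q}\le1+\sqrt{\frac{\gamma}{4N_*}}+\frac{y}{\sqrt{4N_*\gamma}}\bigg)=\exp\big(-e^{-y}/2\big)\,.
\]
\end{theorem}

We have $\sqrt d/q=1+d/(2N)+O(d^2/N^2)$. The Ramanujan bound therefore corresponds to $y=(d^2/N-\gamma)/2+o(1)$ when $d^2/N-\gamma$ is bounded, and to $y\to\pm\infty$ when $d^2/N-\gamma\to\pm\infty$. This gives the following threshold.

\begin{corollary}
Uniformly for $2\le d\le N/2$,
\[
\P\big(|\lambda_2|\le\sqrt d\big)=\exp\bigg(-\frac{\sqrt N\,e^{-d^2/(2N)}}{\sqrt{8\pi}\,\log N}\bigg)+o(1)\,.
\]
In particular, almost all $d$-regular digraphs on $N$ vertices are Ramanujan if and only if $d^2/N-\log N+2\log\log N\to\infty$.
\end{corollary}

Our second result concerns the typical eigenvalues at the edge. Let $\Gamma_k$ be a $k\times k$ matrix of independent standard Gaussians in $\mathbb F\in\{\mathbb R,\mathbb C\}$, and let $z_1,\dots,z_k$ be the eigenvalues of $\Gamma_k/\sqrt k$. The point process $\{\sqrt k(z_i-1)\}$ converges in distribution \cite{BS}. We denote the limit by $\mathrm{Gin}_{\mathbb F}$.

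\begin{theorem}\label{thm:edge}
Let $2\le d\le N/2$, and fix $\omega\in\mathbb C$ with $|\omega|=1$. In the vague topology, the point process
\[
\big\{\sqrt{N_*}\,(\bar\omega\lambda_i/q-1):2\le i\le N\big\}
\]
converges in distribution to $\mathrm{Gin}_{\mathbb R}$ if $\omega=\pm1$, and to $\mathrm{Gin}_{\mathbb C}$ otherwise.
\end{theorem}

For Gaussian matrices, the Gumbel law is due to Rider \cite{Rid} and Rider and Sinclair \cite{RS}. For matrices with independent entries, edge universality was proved by Cipolloni, Erd\H os and Schr\"oder \cite{CES}, and the Gumbel law, in the complex case, by Cipolloni, Erd\H os and Xu \cite{CEX2}. Sparse Erd\H os--R\'enyi digraphs were treated in \cite{He2}.

Our starting point is the key idea of \cite{He}, which builds on \cite{BKY,BHKY}. One keeps the full indicator that two edges can be switched, and sums it exactly using regularity. The blocked switchings then collapse into a cubic polynomial in the adjacency matrix, and one obtains an integration by parts formula that is accurate at every density. Lemma \ref{lem:ibp} is the directed form of this formula, and Lemma \ref{lem:two} is a second order companion. Here they also cover bounded degrees, because a directed switching has rank one and typically changes the Green function near the edge by a relative amount $N^{-1/4}$.

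The rest of the proof follows the outline of the three-step strategy \cite{EY}; see \cite{MO} for its use in the non-Hermitian bulk. We first estimate the Green function at distance $t=N^{-1/2+\delta}$ outside the spectrum. We then add a Gaussian component of variance $t$, and move the dependence on the spectral parameter onto that component. What remains is a Gaussian matrix with unequal row variances, which a replacement argument of Lindeberg type turns into a Ginibre matrix of size about $t^2N_*$. We count eigenvalues inside contours on which a smooth cutoff controls the Green function, so we need no least singular value estimate for $X$. The errors are proportional to the probability that the cutoff fails, which lets us reach the rare events behind Theorem \ref{thm:gumbel}. We also borrow the exclusion of tangles from \cite{Fri,Cos} and the resampling of two rows from \cite{Cook17}.

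Section \ref{sec2} contains the switching identities. Section \ref{sec3} bounds the entries of the Green function, and Section \ref{sec4} expands products of Green functions under switchings. Section \ref{sec5} treats the self-consistent equations outside the spectrum. Section \ref{sec6} makes the comparison with the Ginibre ensemble, and Section \ref{sec7} proves the main results.

\paragraph{Conventions.} All estimates are uniform in $2\le d\le N/2$. We write $a\lesssim b$ for $a=O(b)$. An event is \emph{negligible} if its probability is $O_D(N^{-D})$ for every fixed $D$. A statement holds \emph{with very high probability} on an event if its failure on that event is negligible. We write $a\prec b$ if $|a|\le N^{c}b$ with very high probability for every fixed $c>0$. Our integrands are bounded by polynomials in $N$ and in Gaussian variables, so negligible events contribute $O(N^{-D})$ to expectations. The operator, trace and Hilbert--Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$, and $|\cdot|_\infty$ is the largest modulus of an entry.

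\section{Directed switchings}\label{sec2}

Let $p:=d/N$, $P:=1-\mathbf e\mathbf e^T$, $Y:=q^{-1}(X-d\,\mathbf e\mathbf e^T)$ and $S:=Y^TY$. Then $Y=PYP$, the rows and columns of $Y$ are unit vectors, and its eigenvalues are $0,\lambda_2/q,\dots,\lambda_N/q$. By \cite[Theorem B]{TY}, if $c,D>0$ are fixed and $N^c\le d\le N/2$, then $\|Y\|=O_{c,D}(1)$ with probability at least $1-N^{-D}$. Since also $\|Y\|\le d/q$, for all degrees we have
\begin{equation}\label{norm}
\|Y\|\prec1\,.
\end{equation}

\subsection{Integration by parts}
Define
\[
\xi_{ij}^{kl}:=(e_i-e_k)(e_j-e_l)^T\,,\qquad \chi_{ij}^{kl}:=X_{il}X_{kj}(1-X_{ij})(1-X_{kl})\,.
\]
If $\chi_{ij}^{kl}=1$, then $X+\xi_{ij}^{kl}$ is again a regular digraph. We call it a \emph{switching of the pair} $(i,k)$.

\begin{lemma}\label{lem:ibp}
For any function $F$ and any $i,j$,
\[
\E\big(Y+N^{-1}YY^TY\big)_{ij}F(X)=\frac1{Nq^3}\sum_{kl}\E\chi_{ij}^{kl}\big(F(X+\xi_{ij}^{kl})-F(X)\big)\,.
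\]
\end{lemma}
\begin{proof}
Switching is a bijection, so $\E\chi_{ij}^{kl}F(X+\xi_{ij}^{kl})=\E\chi_{il}^{kj}F(X)$. With $T:=(XX^TX)_{ij}$, regularity gives
\[
\sum_{kl}(\chi_{il}^{kj}-\chi_{ij}^{kl})=X_{ij}(Nd-2d^2+T)-(1-X_{ij})(d^2-T)=Nq^2X_{ij}-d^2+T\,.
\]
Now insert $X_{ij}=qY_{ij}+p$ and $T=q^3(YY^TY)_{ij}+pd^2$.
\end{proof}

\subsection{Switchings of two rows}
Fix $i,k$ and put $u:=e_i-e_k$. The sets $\{j:X_{kj}>X_{ij}\}$ and $\{l:X_{il}>X_{kl}\}$ both have size
\[
\Delta_{ik}:=q^2\big(1-(YY^T)_{ik}\big)\le d\,.
\]
Choose a uniform matching between them, and attach the vector $v=e_j-e_l$ to each matched pair. Then $Y^Tu=-q^{-1}\sum_vv$. To \emph{flip} $v$ is to replace $X$ by $X+uv^T$ and keep the matching; this turns $v$ into $-v$. Flips commute and preserve the joint law of $X$ and the matching. For a function $F$ of $i,k$, $v=e_j-e_l$ and $v'=e_{j'}-e_{l'}$, we define
\[
\langle F\rangle:=\frac1{N^2}\sum_{ik}\frac{\Delta_{ik}}{q^6}\,\E_{\rm matching}\sum_{v\ne v'}F\,.
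\]
Under this average each pair $(i,k)$ has weight $O(N^{-2})$. Given $i,k$, the weight of a value of $(j,l)$, $(j,l')$, $(j',l)$ or $(j',l')$ is $O(N^{-2}d^{-2})$.

\begin{lemma}\label{lem:two}
If $\Phi=P\Phi P$, then
\[
\tr(S-1)\Phi=\frac{q^2}2\langle Nv^T\Phi v'\rangle+O\big(\|Y\|^4(N^{-1}\|\Phi\|_1+|\Phi|_\infty)\big)\,.
\]
\end{lemma}
\begin{proof}
We have $\sum_{v,v'}v^T\Phi v'=q^2u^TY\Phi Y^Tu$. The rows and columns of $YY^T$ and $Y\Phi Y^T$ sum to zero, so
\[
\frac1{N^2}\sum_{ik}\frac{\Delta_{ik}}{q^4}\sum_{v,v'}v^T\Phi v'=\frac2N\tr S\Phi+\frac2{N^2}\tr S^2\Phi\,.
\]
Since $\sum_{ik}\chi_{ij}^{kl}=q^4(1-S_{jl})^2$, the terms with $v=v'$ contribute on average
\[
\frac2{N^2}\sum_{jl}(1-S_{jl})^2(\Phi_{jj}-\Phi_{jl})=\frac2N\tr\Phi+\frac4{N^2}\tr S\Phi+O\big(N^{-2}\|S\|_2^2|\Phi|_\infty\big)\,.
\]
Subtract, and multiply by $N/2$.
\end{proof}

\subsection{Short cycles}
Fix $\fa:=10^{-3}$, and let $\ell$ be the least positive integer with $d^\ell\ge N^{\fa}$. Then $q^\ell\gtrsim N^{\fa/2}$. If $\ell=1$, we let $\Omega$ be the whole probability space and call every pair $(i,k)$ \emph{generic}.

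Suppose $\ell\ge2$, so that $d<N^{\fa}$ and $d^\ell\le N^{2\fa}$. Cycles and distances refer to the underlying undirected multigraph, and a cycle is \emph{short} if its length is at most $5\ell$. Let $\Omega$ be the event that there are at most $N^{1/5}$ short cycles and that any two are more than $5\ell$ apart. The pair $(i,k)$ is \emph{generic} if $i$ and $k$ are more than $5\ell$ away from each other and from every short cycle.

\begin{lemma}\label{lem:geo}
Suppose $\ell\ge2$.
\begin{enumerate}
\item[(i)] We have $\P(\Omega)\ge1-N^{-1/10}$. On $\Omega$, the fraction of non-generic pairs is $O(N^{-3/4})$.
\item[(ii)] A switching of a generic pair leaves it generic and does not change $\mathbf 1_\Omega$.
\item[(iii)] On $\Omega$, the forward breadth-first search from any vertex to depth $2\ell$ finds at most one non-tree edge. In particular $|X^r|_\infty\le2$ for $r\le2\ell$.
\end{enumerate}
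\end{lemma}
\begin{proof}
(i) Condition on the presence of at most $\sqrt N$ given edges. A further edge can be removed by at least $Nd-2d^2-\sqrt N$ switchings that keep the given edges, and inserted by at most $d^2$. Its conditional probability is thus at most $2p$. Hence the expected number of short cycles is $O((4d)^{5\ell})=O(N^{30\fa})$. Two nearby short cycles yield a path on $r\le15\ell$ vertices with one additional edge from each endpoint to the path. The expected number of these is at most $\sum_rr^2N^r(4p)^{r+1}\le N^{-1+100\fa}$. Finally, a ball of radius $5\ell$ has $O(N^{20\fa})$ vertices.

(ii) The multigraph obtained by merging $i$ and $k$ is unchanged by the switching. The pair is generic exactly when the merged vertex is more than $5\ell$ away from all short cycles of this multigraph. In that case the merging affects neither the short cycles nor the paths of length at most $5\ell$ between them.

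(iii) Two non-tree edges would give two nearby short cycles. With one such edge, a directed walk from the root is determined by its endpoint, its length, and whether it uses that edge.
\end{proof}

\section{Entries of the Green function}\label{sec3}

Let $W:=N^{-1/2}P\Gamma_NP$ be real or complex and independent of $X$. We consider
\[
H=\alpha Y+\beta W\,,\qquad|\alpha|\le1+N^{-1/4}\,,\quad|\beta|\le N^{-0.24}\,,
\]
and the Green function $G\equiv G(H):=P(1-PHP)^{-1}P$. Its rows and columns sum to zero, and
\begin{equation}\label{res}
G=P+HG\,,\qquad G(H+uv^T)=G+\frac{Guv^TG}{1-v^TGu}\,.
\end{equation}
Fix a small $\nu\in(0,10^{-4}]$ and a deterministic $g\in[N^{0.49},N^{0.51}]$. Let $\rho$ be the largest Euclidean norm of a row or column of $G$, put $A:=\alpha X/q$ and $\Gl:=\sum_{0\le r<\ell}A^r$, and define
\[
K:=\sqrt{Ng}\,,\quad\theta:=\sqrt{g/N}\,,\quad\tau:=\frac{\|G\|_2^2}{K^2}\,,\quad\Lambda:=N^{\fa/4}|G-\Gl|_\infty+\frac{\rho}{N^{8\nu}\sqrt g}\,.
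\]
If $G$ does not exist, we set $\tau=\Lambda=\infty$. In the expression $N^{C\nu}$, the constant $C$ never depends on $\nu$. On $\Omega\cap\{\Lambda=O(1)\}$ we have $|G|_\infty=O(1)$ and $\rho\le N^{0.26}$. Moreover, $G_{ab}=O(N^{-\fa/4})$ unless there is a directed walk of length less than $\ell$ from $a$ to $b$.

\begin{lemma}\label{lem:stab}
Suppose that $\Omega$ holds and $\Lambda=O(1)$, and let $X+uv^T$ be a switching of a generic pair $(i,k)$. Then
\begin{equation}\label{small}
q^{-1}|G_{cr}|\lesssim N^{-\fa/4}\quad\text{if $r\in\{i,k\}$ and $c$ is an out-neighbour of $i$ or $k$.}
\end{equation}
On the segment from $X$ to $X+uv^T$, the Green function exists, $|G|_\infty$ and $\rho$ change by bounded factors, and $G/K$ changes by $O(N^{C\nu}\theta)$ in Hilbert--Schmidt norm. At the endpoint, $\Lambda=O(1)$. The same holds on the square spanned by two flips.
\end{lemma}
\begin{proof}
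For $\ell=1$, \eqref{small} follows from $q\gtrsim N^{\fa/2}$. For $\ell\ge2$, genericity excludes directed walks of length less than $\ell$ from $c$ to $r$. All claims except the bound on $G-\Gl$ now follow from \eqref{res}, and so does that bound if $\ell=1$. If $\ell\ge2$, then $v^TA^ru=0$ for $r<\ell$, so $\Gl$ changes by $\frac\alpha q\sum_{r+s\le\ell-2}A^ruv^TA^s$. By Lemma \ref{lem:geo}(iii), this equals $\frac\alpha q\Gl uv^T\Gl+O(\ell q^{-\ell})$ entrywise. It therefore agrees with the change of $G$ up to $O(N^{-\fa/4})$.
\end{proof}

The main result of this section shows that a bound on $\tau$ creates a gap in the range of $\Lambda$.

\begin{proposition}\label{prop:gap}
Fix $C_0>0$. With very high probability, the following holds simultaneously for all $\alpha,\beta$. If $\Omega$ holds, $\tau\le C_0N^\nu$ and $\Lambda\le C_0$, then
\begin{equation}\label{gap}
\Lambda\le N^{-\nu}\qquad\text{and}\qquad\frac1{Nd}\sum_{ij}X_{ij}|G_{ji}|^2\le N^{18\nu}\theta^2\,.
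\end{equation}
\end{proposition}
\begin{proof}
By a net argument we may fix $\alpha,\beta$. We work on the event in the hypothesis. Let $\Pi=1$ and $\kappa=\sqrt{C_0N^\nu g}$, or let $\Pi=e_be_b^T$ and $\kappa=N^{-0.24}$. In both cases $\|G\Pi\|_2\le\sqrt N\kappa$. Write $f_j:=\|e_j^TG\Pi\|$. For $u,y\perp\mathbf e$ and $c\in\mathbb C$, the matrix
\begin{equation}\label{adj}
\widetilde G:=(1+cy^TGu)G-cGuy^TG
\end{equation}
is a scalar multiple of $P\operatorname{adj}(1-H+cuy^T)P$, and $y^T\widetilde G=y^TG$.

(i) \emph{The Gaussian part.} Take $u=Pe_a/\|Pe_a\|$, $y=W^Tu$ and $c=\beta$. The adjugate is independent of the Gaussian vector $y$, so $\|y^TG\Pi\|\prec N^{-1/2}\|\widetilde G\Pi\|_2\prec(1+|\beta|\rho)\kappa$. Hence
\begin{equation}\label{gauss}
\|\beta e_a^TWG\Pi\|\prec N^{-1/5}\kappa\,.
\end{equation}

(ii) \emph{Large degrees.} Suppose $d\ge N^\nu$. We claim that
\begin{equation}\label{dense}
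\|e_a^TAG\Pi\|\prec\kappa+q^{-1}\max_jf_j\,.
\end{equation}
In \eqref{adj} take $u=e_a-e_k$, $y=Y^Tu$ and $c=\alpha/2$. The adjugate is unchanged by flips of the pair $(a,k)$, while $y=-q^{-1}\sum v$ is a sum with independent signs. Put $\widetilde f_j:=\|e_j^T\widetilde G\Pi\|$. Khintchine's inequality, followed by Hoeffding's inequality for $\sum_j(X_{aj}-X_{kj})\widetilde f_j^2$, gives
\[
\|y^TG\Pi\|^2\prec\frac1d\sum_j|X_{aj}-X_{kj}|\widetilde f_j^2\prec\frac1d\sum_jX_{kj}\widetilde f_j^2+\frac1d\max_j\widetilde f_j^2\,.
\]
By \eqref{res} and \eqref{gauss}, $cy^TGu=O(1)$, so $\widetilde f_j\lesssim f_j+|(Gu)_j|\,\|y^TG\Pi\|$. Since $(Gu)_j=O(N^{-\nu/2})$ for $j\notin\{a,k\}$, the second summand can be absorbed into the left side. We now average over $k$. The average of $y$ is $Y^Te_a$, so \eqref{dense} follows by convexity.

(iii) \emph{Small degrees.} Suppose $\ell\ge2$, $r\le\ell$ and $d^r\ge N^\nu$. We claim that
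\begin{equation}\label{sparse}
\|e_a^TA^rG\Pi\|\prec d^{3r}\kappa+q^{-r}\max_jf_j\,.
\end{equation}
Fix $W$, a depth $1\le s\le r$, a dyadic level $\eta\ge d^{2r}\kappa$, and $m\in\mathbb N$. Let $\mathcal B$ be the set of $X$ that satisfy the hypothesis and in which the search from $a$ finds more than $m$ vertices $j$ at depth $s$ with $\eta\le f_j<2\eta$. As $|X^r|_\infty\le2$ and there are $O(\log N)$ depths and levels, it suffices to show that $\P(\mathcal B)=O_m(d^{-3rm})$.

Let $X\in\mathcal B$. At most one vertex of depth $s$ is an ancestor of (or equal to) the tail of the non-tree edge. Choose $j_1,\dots,j_m$ as above, different from that vertex, and let $i_1,\dots,i_m$ be their parents. There is no directed walk of length less than $\ell$ from any $j_b$ to any $i_{b'}$. Next choose edges $(k_b,l_b)$ with $f_{l_b}\le\eta$, such that the $k_b$ are more than $5\ell$ away from $a$, from each other and from all short cycles. There are at least $(Nd/2)^m$ choices. Let $U$ and $V$ have columns $e_{i_b}-e_{k_b}$ and $e_{j_b}-e_{l_b}$. Then $X':=X-UV^T$ is a regular digraph, and $V^TGU$ and $e_{j_b}^TGU$ are $o(1)$. By the Woodbury formula, the Green function of $X'$ satisfies
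\[
\|e_{j_b}^TG'\Pi\|\ge\eta/2\,,\qquad\|G'\Pi\|_2\le\sqrt N\kappa+O(\rho\eta)\,.
\]
Given $X'$, there are thus $O(Nd^{-4r})$ possibilities for each $j_b$. There are $O(d^{r-1})$ for $i_b$, which is still reached from $a$ in $s-1$ steps, and then $d^2$ for $(k_b,l_b)$. Double counting proves the bound on $\P(\mathcal B)$.

(iv) \emph{The bound on $\Lambda$.} Iterating \eqref{res} gives
\[
G=\sum_{s<r}A^s(P+\beta WG)+A^rG\,.
\]
For $r\le\ell$, the rows of $\sum_{s<r}A^s$ have $\ell^1$-norm $O(N^{\fa})$. First take $\Pi=e_be_b^T$ and $r=\ell$. Then \eqref{gauss}, with \eqref{dense} if $\ell=1$ and \eqref{sparse} otherwise, gives $|G-\Gl|_\infty\prec N^{-\fa/2}$. Next take $\Pi=1$. We use \eqref{dense} if $d\ge N^\nu$, and otherwise \eqref{sparse} with $N^\nu\le d^r\le N^{2\nu}$. This gives $\max_jf_j\prec N^{6\nu}\kappa+N^{-\nu/2}\max_jf_j$. Columns are treated by transposition. Hence $\rho\prec N^{6.5\nu}\sqrt g$, and the first bound in \eqref{gap} follows.

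(v) \emph{The average over edges.} Let $\Theta:=N^{16\nu}\theta^2$, $Z:=\Theta+(Nd)^{-1}\sum X_{ij}|G_{ji}|^2$ and $E_s:=\Omega\cap\{\Lambda\le1,\tau\le sN^\nu\}$. Fix $m$, apply Lemma \ref{lem:ibp} to $F_{ij}=\mathbf 1_{E_s}|G_{ji}|^2Z^{m-1}$, and sum over $i,j$. Using $\|YY^TY\|_2\prec\sqrt N$ for the cubic term, we get
\[
a_s:=\E\mathbf 1_{E_s}Z^m\lesssim\Theta\,\E\mathbf 1_{E_s}Z^{m-1}+\frac1{(Nd)^2}\sum_{ijkl}\E\chi_{ij}^{kl}F_{ij}(X+\xi_{ij}^{kl})+N^{-D}\,.
\]
For non-generic pairs we undo the switching. By Lemma \ref{lem:geo}, their contribution is absorbed into the first term. Suppose that $(i,k)$ is generic and $X+\xi\in E_s$. By Lemma \ref{lem:stab} and (iv), $X\in E_{s+1}$ outside a negligible event. Moreover, \eqref{res} and \eqref{small} give
\[
Z(X+\xi)\lesssim Z+\rho^2/N\lesssim Z\,,\qquad|G_{ji}(X+\xi)|\lesssim|G_{ji}|+N^{-\fa/4}|G_{li}|\,.
\]
As $\chi_{ij}^{kl}\le X_{il}X_{kj}$, we find
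\[
a_s\lesssim\E\mathbf 1_{E_{s+1}}(\Theta+N^{-\fa/2}Z)Z^{m-1}+N^{-D}\lesssim N^{-\nu}a_{s+1}+(N^\nu\Theta)^m\,.
\]
Each $a_s$ is $O(1)$, so a bounded number of iterations gives $a_s\lesssim(N^\nu\Theta)^m$. Markov's inequality completes the proof.
\end{proof}

\section{Expansions under switchings}\label{sec4}

\subsection{Weights and chains}
We consider families $H_w=\alpha_wY+\beta_wW_w$, $w\in\cC$, of two kinds.
\begin{enumerate}
\item[(A)] The set $\cC$ is a single point. We put $I:=N^{-\nu}\tau$ and $\tau_r:=K^{-2r}\tr(GG^*)^r$.
\item[(B)] The set $\cC$ is the formal disjoint union of the boundaries of at most $N$ planar regions. Each boundary is a piecewise smooth closed curve of length between $N^{-1}$ and $N$. On each region, $\alpha_w$ and $\beta_w$ are affine in $w$ with bounded coefficients, and $W_w$ is one copy of $W$. The copies on two regions are equal or independent. We put $I:=\int_{\cC}\tau_w^m\,dw$, where $dw$ is arc length normalized to mass one and $m:=\lceil6/\nu\rceil$. The vector $\cN$ lists the number of zeros of $\det(1-H_w)$ in each region.
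\end{enumerate}
In case (B), $\tau_w^{-1/2}$ is $N$-Lipschitz in $w$ with very high probability. So in both cases, $I=O(1)$ implies $\sup_w\tau_w=O(N^\nu)$. Fix a smooth nonincreasing $\varphi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and set
\[
\Lambda:=\sup_w\Lambda_w\,,\qquad h:=\mathbf 1_\Omega\,\varphi(\Lambda)\,.
\]

Let $f$ be a fixed smooth function with compact support. In case (A), a \emph{weight} is a function
\[
\psi=f(I)f_1(J)\,,\qquad J=\pm(\tau_r-c)/x\,,
\]
where $r\le3$, $c\in\mathbb R$, $N^{-\fa/100}\le x\le1$, and $f_1$ is fixed, smooth and bounded with bounded derivatives. In case (B), a weight is
\[
\psi=\mathbf 1(\cN\in\cA)\,f(I)\prod_s\tau_{w_s}^{m_s}\,,\qquad0\le m_s\le m\,,
\]
times a bounded deterministic function of boundedly many points $w_s$, where $\cA$ is any set. These points are always integrated over $\cC$. If there is no factor $f_1$, we put $x=1$. For a fixed $\eta>0$, let $E$ be the event that $\Omega$ holds, $\Lambda\le2$, and $I,J$ are within $\eta$ of the supports of $f,f_1$. Errors are measured by
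\[
\Upsilon:=N^{C\nu}x^{-3}\,\P(E)+N^{-D}\,.
\]

A \emph{word} of length $r$ is $K^{-r}$ times a product of $r$ matrices, taken alternately from $\{G_{w_s},\overline{G_{w_s}}\}$ and from the transposes of these. We call the row indices of $X$ \emph{tails} and the column indices \emph{heads}. In accordance with \eqref{res}, the first index of $G$ will always be a head and the second a tail. A \emph{chain} is $N$ times an entry of a word, with indices of these types. A chain of length one, such as $G_{cr}/\theta$, is \emph{short}. On $E$, all other chains are $O(N^{C\nu})$, by the bounds on $\rho$ and $\tau$. Given a bounded set of tails $r$ and heads $c$, we put
\[
\mu:=\theta+\max_{s,c,r}|(G_{w_s})_{cr}|\,.
\]
For $u=e_i-e_k$, let $\partial_v$ be the derivative with respect to $Y$ in the direction $uv^T$. A switching is a step of length $1/q$ in this direction. We shall use three rules.

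\emph{Derivatives.} By \eqref{res}, $\partial_v$ turns a chain of length $r$ into $\theta$ times a linear combination of products of two chains with total length $r+1$. It turns the trace of a word of even length $r$ into $\theta$ times a linear combination of chains of length $r+1$. Each derivative thus adds at most one short chain. If $\Psi$ is a weight times a product of chains, $b$ of which are short, then on $E$
\begin{equation}\label{der}
|\partial_{v_1}\cdots\partial_{v_s}\Psi|\lesssim N^{C\nu}x^{-s}\mu^s(\mu/\theta)^b\,.
\end{equation}
For a generic pair, Lemma \ref{lem:stab} extends this to the segment or square spanned by the switchings. In case (B) the right side carries the additional factor $\prod(1+\tau_w^m)$, over all points $w$ that occur. This factor does not depend on the indices and its integral is $O(1)$ on $E$, so we suppress it. In particular $C$ does not depend on $m$.

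\emph{Averages.} In every average below, the weight of a value $(r,c)$ of one tail and one head is $O(N^{-2}+X_{rc}/(Nd))$. By \eqref{gap}, with very high probability on $E$,
\begin{equation}\label{avg}
\text{the average of $\mu^2$ is }O(N^{C\nu}\theta^2)\,.
\end{equation}

\emph{The cutoff.} Consider the segment or square spanned by switchings of a generic pair, and suppose that $h\ne0$ at one vertex. By Lemma \ref{lem:stab}, $\cN$ is constant on it, and $I$ and $J$ vary by $o(1)$. If $\psi$ does not vanish identically there, then Lemma \ref{lem:geo}(ii) and Proposition \ref{prop:gap} show that, outside a negligible event, all vertices lie in $E$ and have $h=1$. Thus $h$ and $\mathbf 1(\cN\in\cA)$ may be treated as constants in Taylor expansions. Non-generic pairs occur only for $d<N^{\fa}$. For them we do not expand. We undo the switching and use that they form a fraction $O(N^{-3/4})$ wherever $h\ne0$.

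\subsection{Decoupling and the second order formula}

\begin{lemma}\label{lem:dec}
Let $\Psi$ be a weight times a product of chains with tails in $\{i,k\}$ and heads in $\{j,l\}$, at most one of which is short. Then
\[
\frac1{N^2q^4}\sum_{ijkl}\E h\chi_{ij}^{kl}\Psi=\frac1{N^4}\sum_{ijkl}\E h\Psi+O(N^{-1/5}\Upsilon)\,.
\]
\end{lemma}
\begin{proof}
The left side is the uniform average of
\[
\E\,\frac{X_{il}}p\cdot\frac{X_{kj}}p\cdot\frac{1-X_{ij}}{1-p}\cdot\frac{1-X_{kl}}{1-p}\cdot h\Psi\,.
\]
We replace the four factors by $1$, from left to right. Each differs from $1$ by a constant of size at most $q/p$ times an entry of $Y$, to which we apply Lemma \ref{lem:ibp}. This introduces a new tail and a new head, with the prefactor $O(d^{-2})$. Bounding the factors $1-X$ by one, we obtain an average over independent uniform edges and vertices, to which \eqref{avg} applies.

By \eqref{der} and \eqref{avg}, the change of $h\Psi$ under generic switchings contributes $O(\theta\Upsilon)$. For all other terms we use $|\Psi|\lesssim N^{C\nu}/\theta$. The non-generic pairs have weight $O(N^{-3/4})$. The remaining factors of $X$ change only if an index outside the switching equals one of the same type inside it. This has weight $O(N^{-1})$, both before and after the switching. Finally, the cubic term has weight $\prec N^{-1/2}$, since $\|YY^TY\|_2\prec\sqrt N$.
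\end{proof}

\begin{lemma}\label{lem:second}
Let $\Phi$ be a word of even length whose indices are heads. Then
\[
\E h\psi\tr(S-1)\Phi=\frac18\E h\big\langle\partial_v\partial_{v'}(\psi Nv^T\Phi v')\big\rangle+O(N^{-\fa/4}\theta^2\Upsilon)=O(\theta^2\Upsilon)\,.
\]
\end{lemma}
\begin{proof}
We apply Lemma \ref{lem:two}. Its error contributes $O(\Upsilon/N)$ by \eqref{norm}, and the non-generic pairs contribute $O(N^{\fa-3/4}\Upsilon)$. For a generic pair, put $F:=h\psi Nv^T\Phi v'$. Averaging over the flips of $v$ and $v'$ replaces $F$ by
\[
\tfrac14\big(F(X)-F(X+uv^T)-F(X+uv'^T)+F(X+u(v+v')^T)\big)\,.
\]
By \eqref{der} and \eqref{small}, this equals
\[
\tfrac1{4q^2}h\,\partial_v\partial_{v'}(\psi Nv^T\Phi v')+O\big(\mathbf 1_EN^{C\nu-\fa/4}x^{-3}q^{-2}\mu^2\big)\,.
\]
Since $\mu=O(1)$, the non-generic pairs can be put back into the main term at the cost $O(N^{-3/4}\Upsilon)$. Both claims now follow from \eqref{der} and \eqref{avg}.
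\end{proof}

\section{Self-consistent equations outside the spectrum}\label{sec5}

From now on we fix $\delta\in(0,10^{-6}]$, take $\nu$ small enough in terms of $\delta$, and set
\[
t:=N^{-1/2+\delta}\,,\qquad n:=t^2N_*\asymp N^{2\delta}\,.
\]
In this section we are in case (A), with $\beta=0$ and $g=1/t$. Note that $(1-q^{-2})\theta^2/t=1/n$. Let $\Phi_r:=K^{-2r}(GG^*)^r$. From $\alpha YG=G-P$ we get
\begin{equation}\label{sce}
(1-|\alpha|^2)\tau_r=|\alpha|^2\tr(S-1)\Phi_r+K^{-2r}\tr\big[(G+G^*-P)(G^*G)^{r-1}\big]\,.
\end{equation}

\begin{proposition}\label{prop:rig}
With very high probability on $\Omega$, we have $\tau\le2N^\nu$ and $\Lambda\le N^{-\nu}$ for all $|\alpha|^2\le1-t$. In particular $|\lambda_2|\le q(1+t)$, and $\rho^2\prec1/t$.
\end{proposition}
\begin{proof}
Fix $\alpha$, and let $f\ge0$ be supported in $[1,3]$. Multiply \eqref{sce} for $r=1$ by $hf(I)$. The left side of \eqref{sce} is then at least $N^\nu t$, and its last term is $O(t)$. Lemma \ref{lem:second} gives $\E hf(I)\lesssim\Upsilon/n$. For fixed intervals $B,B'\subset[1,3]$, where $B'$ is a neighbourhood of the closure of $B$, we conclude that
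\begin{equation}\label{ladder}
\P(\Omega,\Lambda\le2,I\in B)\lesssim N^{-\delta}\,\P(\Omega,\Lambda\le2,I\in B')+N^{-D}\,.
\end{equation}
By a bounded number of iterations, $\Omega\cap\{\Lambda\le2,I\in[3/2,5/2]\}$ is negligible. By a net argument, with very high probability on $\Omega$ no $\alpha$ has $I=2$ and $\Lambda\le1$. By Proposition \ref{prop:gap}, none has $I\le2$ and $\Lambda=1$. Both quantities are $o(1)$ at $\alpha=0$, so continuity along rays gives $I<2$ and $\Lambda<1$ throughout. The remaining claims follow from \eqref{gap}, as $\nu$ is arbitrarily small.
\end{proof}

\begin{proposition}\label{prop:traces}
Let $|\alpha|^2=1-t$, and put $(c_1,c_2,c_3):=(1,1/n,0)$. With very high probability on $\Omega$,
\[
|\tau_r-c_r|\le n^{-r/2-1/13}\qquad(r=1,2,3)\,.
\]
\end{proposition}
\begin{proof}
We have $\Gl_{aa}=1$ unless $a$ lies on a short cycle, so $\tr G=N+O(N^{1-\fa/4})$. For $r\ge2$, the last term of \eqref{sce} is $O(N^{C\nu}/K)$. Take $\psi=f(I)f_1(J)$ with $f=1$ on $[0,3]$. By Proposition \ref{prop:rig}, we may replace $hf(I)$ by $\mathbf 1_\Omega$ and ignore the derivatives of $f$. Lemma \ref{lem:second} yields
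\begin{equation}\label{exp}
\E\mathbf 1_\Omega f_1(J)\big(\tau_r-\mathbf 1(r=1)\big)=\frac{|\alpha|^2\theta^2}{8t}\sum_{s=0}^2x^{-s}\E\mathbf 1_\Omega f_1^{(s)}(J)\langle T_s\rangle+O(N^{-\fa/4}\Upsilon)\,,
\end{equation}
where $T_s$ is a linear combination of products of chains, each with at most two short chains. Define the \emph{degree} of a product as the sum of $(\text{length}-2)$ over its chains. The products in $T_s$ have degree $2r(s+1)-4$.

(i) \emph{Products with a chain of length at least three.} Since $\|G\|/K\le\tau_2^{1/4}$, a chain of length $b\ge2$ is $O(N^{C\nu}\tau_2^{(b-2)/4})$. If $b\ge3$, we may instead bound its first two factors by the norm of a row of $GG^*$ or $G^*G$. This shows that its average modulus is $O(N^{C\nu}\tau_2^{(b-1)/4})$. We use the first bound and \eqref{avg} if the product has a short chain, and the second bound for one chain otherwise. A product of degree $e$ then satisfies
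\begin{equation}\label{deg}
\langle|\text{product}|\rangle\lesssim N^{C\nu}\tau_2^{(e+1)/4}\,.
\end{equation}

(ii) \emph{The other products.} For $(r,s)=(1,0)$ we only use $\langle|T_0|\rangle\lesssim N^{C\nu}$. What remains are products of three chains of length two, for $(r,s)=(1,1)$ and $(2,0)$. Put $B:=NGG^*/K^2$ and $B':=NG^*G/K^2$. For $(1,1)$, these products contain the factor $v^TBv'$. For $(2,0)$, they come from differentiating the two middle factors of $GG^*GG^*$, and their sum is
\begin{equation}\label{main}
|\alpha|^2(u^TB'u)\big[(v^TBv)(v'^TBv')+(v^TBv')^2\big]\,.
\end{equation}
Expand into monomials in the entries. By flip invariance, \eqref{der} and \eqref{avg}, we may exchange $j$ with $l$, or $j'$ with $l'$, in any monomial at the cost $O(N^{-1/5}\Upsilon)$. If the monomial has an off-diagonal entry, we may thus assume that its indices are $i$ and $k$, or that one lies in $\{j,j'\}$ and the other in $\{l,l'\}$. Each value of such a pair has weight $O(N^{-2})$, so the monomial has average modulus $O(N^{C\nu}\tau_2^{1/2})$.

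Eight monomials of \eqref{main} remain. Each can be brought to the form $B_{jj}B_{l'l'}B'_{aa}$ with $a\in\{i,k\}$. The weight of $(i,k,j,l')$ is $N^{-2}q^{-6}(\Delta_{ik}-1)\chi_{ij}^{kl'}$. We may replace $\Delta_{ik}$ by $q^2$, because $N^{-2}\sum_{ik}|(YY^T)_{ik}|\prec N^{-1/2}$. By Lemma \ref{lem:dec}, each monomial may then be replaced by $(1-q^{-2})\tau_1^3$. Their total contribution to \eqref{exp} is
\begin{equation}\label{lead}
|\alpha|^4n^{-1}\E\mathbf 1_\Omega f_1(J)\tau_1^3+O(N^{-1/5}\Upsilon)\,.
\end{equation}

(iii) \emph{Conclusion.} Let $f_1$ increase from $0$ to $1$ on a subinterval of $[1/2,1]$. First take $r=2$, $J=\tau_2/x$ and $x=N^{C'\nu}/n$ with $C'$ large. The left side of \eqref{exp} is at least $\frac x2\E\mathbf 1_\Omega f_1(J)$. On the support of $f_1'$ we have $\tau_2\le x$, so the right side is $O(N^{C\nu}n^{-1}\P(E)+N^{-D})$. Iterating as in \eqref{ladder}, we find that $\Omega\cap\{J\ge1\}$ is negligible. Thus $\tau_2\prec1/n$.

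Now take $J=\pm(\tau_r-c_r)/x$ and $x=n^{-r/2-1/13}$. Apart from \eqref{lead}, the $s$-th term of \eqref{exp} is at most
\[
N^{C\nu}x^{-s}n^{-r(s+1)/2-1/4}\,\P(E)+N^{-D}\le N^{C\nu}n^{-1/52}x\,\P(E)+N^{-D}\,,
\]
and the error term is smaller. The same iteration proves the claim for $r=1$ and $r=3$. It then proves it for $r=2$, since $|\alpha|^4\tau_1^3=1+O(n^{-1/2})$ in \eqref{lead}.
\end{proof}

\section{Comparison with the Ginibre ensemble}\label{sec6}

We now set $\varepsilon:=\delta/200$ and work in case (B), with $g=N^{1/2+4\varepsilon}$. For $\varpi\ge N^{-10}$, we call a family \emph{$\varpi$-controlled} if
\[
\P\big(\Omega\setminus\{I\le c,\Lambda\le1\}\big)=O_c(\varpi)\quad\text{for every fixed }c>0\,.
\]
A union of uniformly controlled families is controlled by the sum of their parameters $\varpi$.

\subsection{Adding a Gaussian component}
We extend the index set by a conjugate copy of $\cC$, on which $\alpha,\beta,W,H,G$ are replaced by their complex conjugates. For $a,b$ in the extended set, let $\iota_{ab}=1$ if $W_b=\overline{W_a}$ and $\iota_{ab}=0$ otherwise, and define
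\[
\mathcal G_{ab}:=\alpha_a\alpha_b+\iota_{ab}\beta_a\beta_b\,.
\]

\begin{proposition}\label{prop:flow}
Let $\alpha_w,\beta_w$ depend smoothly on $s\in[0,1]$, with $|\alpha_w|=1+O(t)$, $\dot\alpha_w=O(t)$ and $\beta_w,\dot\beta_w=O(\sqrt t)$. Suppose that for all $a,b,s$,
\begin{equation}\label{alt}
|\dot{\mathcal G}_{ab}|\le N^{-1/2-\delta/2}\qquad\text{or}\qquad|\alpha_a\alpha_b-1|\ge N^{-1/2+3\delta}\,.
\end{equation}
If the family is $\varpi$-controlled for one $s$, then it is so for all $s$, and $\P(\Omega,\cN\in\cA)$ varies by $O(\varpi)$, uniformly in $\cA$.
\end{proposition}
\begin{proof}
Let $F:=\mathbf 1(\cN\in\cA)\varphi(I/c)$. Its derivative with respect to $(H_w)_{ij}$ has the density
\[
\partial_{w,ij}F=\mathbf 1(\cN\in\cA)\,c^{-1}\varphi'(I/c)\,m\tau_w^{m-1}K^{-2}(G_wG_w^*G_w)_{ji}\,,
\]
which is $\theta$ times a weight times a chain of length three. Define the symmetric measure
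\[
\mathcal E(da,db):=\frac1N\sum_{ij}\E h\,\partial_{a,ij}\partial_{b,ij}F\,.
\]
It consists of terms $g\,\E h\psi\tr\Phi$, where $\Phi$ is a word of length four or six that starts with $G_a$ and ends with $G_b^T$, and of a term $g\,\E h\psi\tau_a^2$ carried by $b=\bar a$. Its total variation is therefore $O(g\Upsilon)$.

(i) Apply Lemma \ref{lem:ibp} to $h\,\partial_{a,ij}F$ and expand to first order. The cubic term contributes $O(\sqrt g\,\Upsilon)$, the non-generic pairs $O(N^{1/4+\fa}\theta\Upsilon)$, and the Taylor remainder $O(g\theta\Upsilon)$. Lemma \ref{lem:dec} then gives, after integration over $a$,
\[
\sum_{ij}\E hY_{ij}\partial_{a,ij}F=\frac1{N^3}\sum_{ijkl}\E h\,\partial_v\partial_{a,ij}F+O(gN^{-1/5}\Upsilon)\,.
\]
The rows and columns of $G$ sum to zero, so only the part $e_ie_j^T$ of $uv^T$ survives the sum over $k,l$. For $W$ we use Gaussian integration by parts. By Proposition \ref{prop:gap}, the derivatives of the Lipschitz function $h$ in $s$ and in $W$ contribute $O(N^{-D})$. Altogether,
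\begin{equation}\label{flow}
\frac{d}{ds}\E hF=\frac12\int\dot{\mathcal G}_{ab}\,\mathcal E(da,db)+O(tgN^{-1/5}\Upsilon)\,.
\end{equation}

(ii) The pairs satisfying the first condition in \eqref{alt} contribute $O(N^{4\varepsilon-\delta/2}\Upsilon)$. The other pairs have $b\ne\bar a$. For them, $H_aG_a=G_a-P$ and $\|W\|\prec1$ give, on $E$,
\begin{align*}
\tr\Phi&=\tr H_a\Phi H_b^T+O(N^{C\nu}/K)\\
&=\alpha_a\alpha_b\tr S\Phi+\beta_a\tr W_a\Phi+\beta_b\tr\Phi W_b^T+O(N^{C\nu}t)\,.
\end{align*}
Multiply by $h\psi$ and take expectations. The derivative of $\psi\Phi_{ij}$ with respect to an entry of $W$ is $O(N^{C\nu-1}\sqrt t)$, so by Gaussian integration by parts the terms with $W$ are $O(t\Upsilon)$. Lemma \ref{lem:second} and $\theta^2\le t$ now give
\[
(1-\alpha_a\alpha_b)\,\E h\psi\tr\Phi=O(t\Upsilon)\,.
\]
As $\dot{\mathcal G}_{ab}=O(t)$, these pairs contribute $O(gt^2N^{1/2-3\delta}\Upsilon)=O(N^{4\varepsilon-\delta}\Upsilon)$ to \eqref{flow}.

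(iii) Put $b_c(s):=\E(\mathbf 1_\Omega-h\varphi(I/c))$. With $\eta=c/2$ we have $\P(E)\le b_{c/4}(s)$. We have thus shown that
\[
\Big|\frac d{ds}\E hF\Big|\le N^{-\delta/4}b_{c/4}(s)+N^{-D}\,.
\]
Taking $\cA$ to be everything gives $\sup_sb_c\le O(\varpi)+N^{-\delta/4}\sup_sb_{c/4}$. By iteration, $\sup_sb_c=O(\varpi)$ for each fixed $c$. Together with Proposition \ref{prop:gap}, this proves both claims.
\end{proof}

\subsection{Gaussian matrices with unequal row variances}
For the rest of this section, $\cC$ is the boundary of a bounded number of regions in the disc $|w|\le N^{\varepsilon/100}$. Put $\zeta_w:=1-w/\sqrt n$, and call an integer $k$ \emph{admissible} if $|k/n-1|\le n^{-1/50}$. Let $\cN_k$ count the zeros of $\det(1-\zeta_w\Gamma_k/\sqrt k)$ in the regions. We define
\begin{equation}\label{varpi}
\varpi:=N^{-10}+\max\P\Big(\sup_{w\in\cC}\|R_w\|_2>n^{3/4}N^{\varepsilon/2}\Big)\,,\qquad R_w:=(1-\zeta_w\Gamma_{k'}/\sqrt k)^{-1}\,,
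\end{equation}
where the maximum is over admissible $k$ and $k'\in\{k,k-1\}$.

For $\bs\in[0,\infty)^{N-1}$, put $\sigma_i:=\sqrt{s_i}$, $\Sigma:=\operatorname{diag}(\sigma_i)$ and $\tau_r(\bs):=\sum_is_i^r$. With $\Gamma=\Gamma_{N-1}$, let $\cN_{\bs}$ count the zeros of $\det(1-\zeta_w\Sigma\Gamma)$, and let
\[
Q_w:=\zeta_w\Gamma(1-\zeta_w\Sigma\Gamma)^{-1}\,.
\]
Let $\mathcal S(B)$ be the set of $\bs$ with
\[
|\tau_1-1|\le Bn^{-1/2-1/40}\,,\qquad|n\tau_2-1|\le Bn^{-1/40}\,,\qquad\tau_3\le Bn^{-3/2-1/13}\,.
\]

\begin{lemma}\label{lem:lind}
Let $\bs\in\mathcal S(1)$ and $k:=\lfloor\tau_1^2/\tau_2\rfloor$. Then $\P(\cN_{\bs}\in\cA)=\P(\cN_k\in\cA)+O(\varpi)$. Moreover, $\sup_{\cC}|Q_w|_\infty\le n^{1/4}N^{3\varepsilon/2}$ with probability $1-O(\varpi)$.
\end{lemma}
\begin{proof}
For a large fixed integer $m'$, define
\[
I':=\sum_{ij}\int_{\cC}\bigg|\frac{(Q_w)_{ij}}{n^{1/4}N^\varepsilon}\bigg|^{2m'}dw\,,\quad F(\bs):=\E\mathbf 1(\cN_{\bs}\in\cA)\varphi(I'/c)\,,\quad b_c(\bs):=1-\E\varphi(I'/c)\,.
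\]

(i) \emph{Derivatives.} We have $\zeta\,\partial_\zeta Q=Q+Q\Sigma Q$ and $\partial_{\sigma_i}Q=Qe_ie_i^TQ$. By the first identity, $I'=O(1)$ implies $\sup_{\cC}|Q|_\infty\le n^{1/4}N^{\varepsilon+C/m'}$. A zero on $\cC$ forces $I'=\infty$, so the integrand of $F$ is smooth in $\sigma$. By the second identity and H\"older's inequality, its derivatives of order $1\le r\le6$ are $O((n^{1/4}N^{2\varepsilon})^r)\mathbf 1(I'\ge c)$.

The function $F$ is symmetric, and it is even in each $\sigma_i$. Hence $\partial_{s_i}F$ is one half of an average of $\partial^2_{\sigma_i}F$ over $[0,\sigma_i]$. On $\mathcal S(B)$ we have $\max s_i\lesssim n^{-1/2-1/39}$, so changing three coordinates within $[0,\max s_i]$ leads to a point of some $\mathcal S(B')$. After enlarging $B'$, we get at all such points
\begin{equation}\label{sder}
|\partial_{\bs}^rF|\lesssim(n^{1/2}N^{4\varepsilon})^r\,\bar b\quad(r=1,2,3)\,,\qquad\bar b:=\sup_{\mathcal S(B')}b_{c/2}\,.
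\end{equation}

(ii) \emph{Replacement.} Suppose that $s_1>s_2\ge s_3>0$. These are the roots of a monic cubic, and they stay real and positive when its constant term is increased slightly. This move preserves $\tau_1$ and $\tau_2$ and decreases $\tau_3$. Along it,
\[
\frac{dF}{d\tau_3}=\frac13\sum_{i=1}^3\frac{\partial_{s_i}F}{\prod_{j\le3,\,j\ne i}(s_i-s_j)}=\frac13\,\mathrm D_{23}\mathrm D_{12}\,\partial_{s_1}F\,.
\]
Here $\mathrm D_{ij}$ subtracts the value with $s_i,s_j$ exchanged and divides by $s_i-s_j$, and we used the symmetry of $F$. By \eqref{sder}, the right side is bounded by $L:=Cn^{3/2}N^{12\varepsilon}\bar b$.

Given $\bs\in\mathcal S(B)$, minimize $\tau_3$ over the compact set of $\bs'\in\mathcal S(B)$ that have the same $\tau_1,\tau_2$ and satisfy $|F(\bs')-F(\bs)|\le L(\tau_3(\bs)-\tau_3(\bs'))$. No move is possible at a minimizer. So its positive coordinates consist of some equal ones and at most one smaller one, and the number of equal ones is $k=\lfloor\tau_1^2/\tau_2\rfloor$. The minimizer is within $\ell^1$-distance $O(n^{-1/2-1/40})$ of a permutation of $\bs_k:=(1/k,\dots,1/k,0,\dots,0)$. Using \eqref{sder} once more,
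\begin{equation}\label{lind}
|F(\bs)-F(\bs_k)|\lesssim\big(N^{12\varepsilon}n^{-1/13}+N^{4\varepsilon}n^{-1/40}\big)\bar b\lesssim N^{-\varepsilon}\bar b\,.
\end{equation}

(iii) \emph{The endpoint.} At $\bs_k$, split $\Gamma$ into blocks with $\Gamma_{00}=\Gamma_k$. Then
\[
Q=\begin{pmatrix}\sqrt k(R-1)&\zeta R\Gamma_{01}\\ \zeta\Gamma_{10}R&\zeta\Gamma_{11}+\zeta^2k^{-1/2}\Gamma_{10}R\Gamma_{01}\end{pmatrix}.
\]
With probability $1-O(\varpi)$, the matrix $R$ and its analogue for the minor of $\Gamma_k$ have Hilbert--Schmidt norm at most $n^{3/4}N^{\varepsilon/2}$ on $\cC$. On this event the Schur complement formula gives $R_{11}-1\prec n^{-1/4}N^{\varepsilon/2}$. Orthogonal or unitary invariance gives $|R-k^{-1}\tr R|_\infty\prec\|R\|_2/k$. Hence $|R-1|_\infty\prec n^{-1/4}N^{\varepsilon/2}$. The other blocks of $\Gamma$ are independent of $R$, so $|Q|_\infty\prec n^{1/4}N^{\varepsilon/2}$, uniformly on $\cC$ by a net argument. Thus $b_c(\bs_k)=O(\varpi)$.

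Now \eqref{lind} gives $\sup_{\mathcal S(B)}b_c\lesssim\varpi+N^{-\varepsilon}\sup_{\mathcal S(B')}b_{c/2}$. By iteration, this is $O(\varpi)$ for all fixed $B$ and $c$. The claims follow from this and \eqref{lind}.
\end{proof}

\subsection{Comparison in a window}
Let $|\omega|=1$. We assume either that $\omega=\pm1$ and all Gaussians are real, or that $|\im\omega|\ge N^{-1/2+4\delta}$ and all Gaussians are complex. With $\vartheta_w:=-w/\sqrt{N_*}$, define
\begin{gather*}
H^{(0)}_w:=\bar\omega(1+\vartheta_w)Y\,,\qquad H^{(1)}_w:=\bar\omega(1+\vartheta_w)\big(\sqrt{1-t}\,Y+\sqrt t\,W\big)\,,\\
H^{(2)}_w:=\bar\omega\big(\sqrt{1-t}\,Y+\zeta_w\sqrt t\,W\big)\,,
\end{gather*}
with counts $\cN^{(0)},\cN^{(1)},\cN^{(2)}$. A nonzero eigenvalue $z$ of $Y$ corresponds to the zero
\begin{equation}\label{coord}
w=\sqrt{N_*}\,(1-\omega/z)
\end{equation}
of $\det(1-H_w^{(0)})$.

\begin{proposition}\label{prop:window}
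Let $\varpi$ be as in \eqref{varpi}. The three families are $\varpi$-controlled, and uniformly in $\omega$ and $\cA$ the following hold.
\begin{enumerate}
\item[(a)] $\P(\Omega,\cN^{(0)}\in\cA)=\P(\Omega,\cN^{(1)}\in\cA)+O(\varpi)$.
\item[(b)] $\P(\Omega,\cN^{(1)}\ne\cN^{(2)})=O(\varpi)$.
\item[(c)] With very high probability on $\Omega$, there is an admissible $k=k(X)$ such that $\P(\cN^{(2)}\in\cA\mid X)=\P(\cN_k\in\cA)+O(\varpi)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Condition on $X$, and let $M:=G(\bar\omega\sqrt{1-t}\,Y)=U\widehat\Sigma V^*$ be a singular value decomposition on $\mathbf e^\perp$, chosen real if $\omega=\pm1$. Put $\Sigma:=\sqrt{t/N}\,\widehat\Sigma$ and $\Gamma:=\bar\omega\sqrt NV^*WU$. Then $\Gamma$ is a standard Gaussian matrix, and $\bs\in\mathcal S(1)$ by Proposition \ref{prop:traces}. The determinant $\det(1-H_w^{(2)})$ is a constant multiple of $\det(1-\zeta_w\Sigma\Gamma)$, so (c) follows from Lemma \ref{lem:lind}. Moreover,
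\[
G(H_w^{(2)})=M+\sqrt{t/N}\,U\widehat\Sigma Q_w\widehat\Sigma V^*\,.
\]
The law of $(Q_w)$ is invariant under conjugation by diagonal sign matrices, which preserves $|Q_w|_\infty$. We apply the Hanson--Wright inequality to the signs, and bound the rows and columns of $M$ by Proposition \ref{prop:rig}. Outside an event of probability $O(\varpi)$, this gives
\[
|G(H^{(2)}_w)-M|_\infty\prec\sqrt{t/N}\;t^{-1}|Q_w|_\infty\lesssim N^{-1/4+3\varepsilon/2}\,,
\]
uniformly on $\cC$ by a net argument. Then $I$ and $\Lambda$ are $o(1)$, so $H^{(2)}$ is $\varpi$-controlled.

We join $H^{(1)}$ to $H^{(2)}$ by the path
\[
\alpha_w=\bar\omega\sqrt{1-t}\,\big(1+(1-s)\vartheta_w\big)\,,\qquad\beta_w=\bar\omega\sqrt t\,\big(1+\vartheta_w+s\vartheta_w(1-t)/t\big)\,.
\]
For any $s,s'$ we have
\[
\alpha_w(s)\overline{\alpha_{w'}(s')}+\beta_w(s)\overline{\beta_{w'}(s')}=1+\vartheta_w+\overline{\vartheta_{w'}}+O(|\vartheta_w\vartheta_{w'}|/t)\,,
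\]
and the derivatives in $s,s'$ obey the bound of the last term, which is $o(N^{-1/2-\delta/2})$. In the real case the same holds without conjugation. In the complex case, the pairs without conjugation satisfy the second condition in \eqref{alt}. By Proposition \ref{prop:flow}, $H^{(1)}$ is $\varpi$-controlled. To get (b), apply the same proposition to two copies of $\cC$ with the same $W$, one staying at $s=0$ and the other following the path. Their counts agree at the start.

Finally, (a) and the control of $H^{(0)}$ follow from Proposition \ref{prop:flow} for the path
\begin{equation}\label{path}
\bar\omega(1+\vartheta_w)\big(\sqrt{1-s^2t}\,Y+s\sqrt t\,W\big)\,.\qedhere
\end{equation}
\end{proof}

\subsection{The Ginibre resolvent}
It remains to estimate $\varpi$. Let $R_w$ be as in \eqref{varpi}, let $w_j$ be the zeros of the corresponding determinant, and put
\[
Z(w):=\E\log_+\frac{\|R_w\|_2}{n^{3/4}N^{\varepsilon/4}}\,.
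\]
The function $\log\|R_w\|_2+\sum_j\log|w-w_j|$ is subharmonic. Applying the mean value inequality on unit discs, and then Markov's inequality, we see that the probability in \eqref{varpi} is at most
\begin{equation}\label{sub}
\int_{\operatorname{dist}(w,\cC)\le1}Z(w)\,d^2w+\P\bigg(\sup_{w\in\cC}\sum_j\log_+\frac1{|w-w_j|}\ge\frac\varepsilon5\log N\bigg)\,.
\end{equation}

\begin{lemma}\label{lem:Z}
For $|w|\le2N^{\varepsilon/100}$ we have $Z(w)\lesssim N^{-\varepsilon/20}$. In particular, the integral in \eqref{sub} is $o(1)$. In the complex case, if also $a:=\re w\ge\frac13\sqrt{\log N}$, then $Z(w)\lesssim N^{-\varepsilon/4}a^Ce^{-2a^2}+N^{-D}$.
\end{lemma}
\begin{proof}
The case $k'=k-1$ amounts to a shift of $w$ by $O(n^{-1/2})$, so let $k'=k$. By Householder reflections fixing $e_1$, the matrix $\Gamma_k$ is similar to an upper Hessenberg matrix $T$ with independent entries. They are standard Gaussian on and above the diagonal, and $T_{j+1,j}$ is the norm of a standard Gaussian vector of dimension $k-j$. Put $a_0:=1$ and $a_j:=\zeta T_{j+1,j}/\sqrt k$, and solve
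\[
a_{j-1}x_{j-1}=x_j-\zeta k^{-1/2}\sum_{l\ge j}T_{jl}x_l\qquad(j=k,\dots,1)
\]
with $x_k\ne0$. Then $\|Re_1\|^2=|x_0|^{-2}\sum_{j\ge1}|x_j|^2$.

Let $y:=N^{-\varepsilon/10}$ and $L:=\lfloor y^2\sqrt k\rfloor$. Condition on the subdiagonal and on the rows $j>L$, and normalize $\sum_{l\ge L}|x_l|^2=1$. With very high probability $|a_0\cdots a_{j-1}|\asymp1$ for $j\le L$. The variables $u_j:=x_j/(a_0\cdots a_{j-1})$, $j=L,\dots,0$, form a martingale. Since $L^2/k\le y^4$, summing its variances gives $\E|u_j|^2\lesssim V:=|u_L|^2+L/k$. Separating the terms with $l\ge L$ from those with $l<L$, we write $u_0=u_L+\xi+\xi'$, where $\xi$ is Gaussian with $\E|\xi|^2\asymp L/k$ and $\E|\xi'|^2\lesssim y^4V$. Hence
\[
\P(|u_0|\le y\sqrt V)\lesssim\min\big\{y\sqrt{Vk/L},\,L/(kV)\big\}+y^2\lesssim y^{2/3}\,.
\]
Also $\sum_{1\le j<L}|x_j|^2\le LV/y$ with probability $1-O(y)$. Thus $\|Re_1\|^2\lesssim y^{-4}\sqrt k$ with probability $1-O(y^{2/3})$. By invariance and the Paley--Zygmund inequality, given $\|R\|_2$ we have $2k\|Re_1\|^2\ge\|R\|_2^2$ with probability bounded below. Therefore $\P(\|R\|_2>n^{3/4}N^{\varepsilon/4})\lesssim N^{-\varepsilon/15}$. Considering the distance of each row of $R^{-1}$ to the span of the others gives the crude bound $\P(\|R\|_2>r)\le k^C/r$. The first claim follows.

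For the second claim we use two known facts about the singular values $\varsigma_j$ of $\Gamma_k/\sqrt k-z$ in the complex case, where $b:=\sqrt k(|z|-1)$ satisfies $1\ll b\le k^{1/10}$. The local law \cite[Theorem 5.2]{AEK} gives $\sum_j(\varsigma_j^2+k^{-3/2})^{-1}\prec k^{3/2}$. The lower tail estimate of \cite{CEX1} gives
\[
\P(\varsigma_{\min}\le rk^{-3/4})\lesssim b^Cr^2e^{-2b^2}\qquad(0<r\le1/b)\,.
\]
We take $z=1/\zeta_w$, for which $b^2=a^2+o(1)$. The first fact implies $\|R\|_2\prec k^{3/4}+1/\varsigma_{\min}$, and we always have $\|R\|_2\le2\sqrt k/\varsigma_{\min}$. Integrating the second fact over $r\le N^{-\varepsilon/8}$ proves the claim.
\end{proof}

\section{Edge universality and the spectral radius}\label{sec7}

\subsection{Proof of Theorem \ref{thm:edge}}
Take finitely many fixed rectangles with no side on the real axis. For admissible $k$, the zeros $w_j$ converge in distribution to $\mathrm{Gin}_{\mathbb F}$, which almost surely has no point on $\cC$. The supremum in \eqref{sub} is therefore tight, and Lemma \ref{lem:Z} gives $\varpi=o(1)$. By Proposition \ref{prop:window} and $\P(\Omega)\to1$, the vector $\cN^{(0)}$ converges in distribution to the counts of $\mathrm{Gin}_{\mathbb F}$. Hence the process of the points \eqref{coord} converges to $\mathrm{Gin}_{\mathbb F}$. On bounded sets these points differ from $\sqrt{N_*}(\bar\omega z-1)$ by $O(N^{-1/2})$. \qed

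\subsection{Proof of Theorem \ref{thm:gumbel}}
We use Section \ref{sec6} at two scales,
\[
\delta':=10^{-6}\,,\quad\varepsilon':=\delta'/200\qquad\text{and}\qquad\delta:=\varepsilon'/1000\,,\quad\varepsilon:=\delta/200\,.
\]
Put
\[
x:=\frac{\sqrt\gamma}2+\frac y{2\sqrt\gamma}\,,\qquad\varrho:=\frac{e^{-2x^2}}{4(2\pi)^{3/2}x^2}\,,\qquad\text{so that}\qquad\pi\sqrt{N_*}\,\varrho\to e^{-y}/2\,.
\]
By Proposition \ref{prop:rig} with a sufficiently small exponent, it suffices to find the probability that $Y$ has no eigenvalue in the annulus $x<\sqrt{N_*}(|z|-1)<N^{\varepsilon/200}$. As $Y$ is real, we need only consider the closed upper half plane. A \emph{sector of width $B$} is the part of the annulus with argument in an interval of length $B/\sqrt{N_*}$. If $\omega$ is its central direction, then in the coordinate \eqref{coord} the sectors used below are within $N^{-1/4}$ of the rectangle $[x,N^{\varepsilon/200}]\times[-B/2,B/2]$. A sector is \emph{occupied} if it contains a zero. Sectors of width $1$ are called \emph{cells} and are treated at scale $\delta$. Sectors of width $B_0:=\lceil N^{5\delta}\rceil$ are called \emph{blocks} and are treated at scale $\delta'$.

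\emph{One sector.} Consider a cell or block to which the complex case of Proposition \ref{prop:window} applies. The eigenvalues of $\Gamma_k/\sqrt k$ form a determinantal process with intensity $\frac k\pi e^{-k|z|^2}\sum_{j<k}(k|z|^2)^j/j!$. By the moderate deviation asymptotics of the Poisson law, within distance one of the sector the $w_j$ have intensity
\[
(1+o(1))\,(2\pi)^{-3/2}a^{-1}e^{-2a^2}\,,\qquad a=\re w\,.
\]
The expected number of points in the sector is thus $(1+o(1))B\varrho$, and in its unit neighbourhood it is $N^{o(1)}B\varrho$. The probability of two points in a set is at most the square of the expected number. Hence $\P(\cN_k\ge1)=(1+o(1))B\varrho$.

The event in \eqref{sub} requires two points within distance one of $\cC$, or one point within distance $N^{-\varepsilon/5}$. Its probability is therefore $o(B\varrho)$. By Lemma \ref{lem:Z}, so is the integral in \eqref{sub}. With Proposition \ref{prop:window} we conclude that
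\begin{equation}\label{one}
\varpi=o(B\varrho)\,,\qquad\P(\Omega,\text{ the sector is occupied})=(1+o(1))B\varrho\,.
\end{equation}

\emph{The real axis.} Consider the two blocks centred at $\pm1$. By \cite{RS}, the spectral radius of the real matrix $\Gamma_k/\sqrt k$ is at most $1+\sqrt{(\log k)/k}$ with probability $1-o(1)$. Since $\sqrt{\log k}\le x/2$, with probability $1-o(1)$ no $w_j$ lies within distance one of the block. Hence $\varpi=o(1)$, and by Proposition \ref{prop:window} these blocks contain no eigenvalue of $Y$ with probability $1-o(1)$.

\emph{Independence.} Cover the rest of the upper half of the annulus by cells. Group these into blocks which are separated by $\lceil N^{4\delta}\rceil$ cells and lie at least $N^{-1/4}$ from the real axis. We obtain $(1+o(1))\pi\sqrt{N_*}/B_0$ blocks, and $o(\sqrt N)$ cells are left over. By \eqref{one}, the leftover cells are empty with probability $1-o(1)$. Since every cell is $o(\varrho)$-controlled, the same holds for the boundaries of all cells.

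Give each block its own independent complex copy of $W$, and let all its cells follow the path \eqref{path} at scale $\delta$. For a point and the conjugate of a point of the same block, $\mathcal G_{ab}$ is constant. All other pairs satisfy the second condition in \eqref{alt}. At $s=0$, the cells of one block form an $o(B_0\varrho)$-controlled family, and the cells of all blocks form an $o(1)$-controlled family. Let $\pi_b(X)$ be the conditional probability, given $X$, that the block $b$ is occupied at $s=1$. At $s=1$ the blocks are conditionally independent. Proposition \ref{prop:flow} and \eqref{one} therefore give
\begin{align}
\P(\text{no block contains an eigenvalue of }Y)&=\E\mathbf 1_\Omega\prod_b(1-\pi_b)+o(1)\,,\label{prod}\\
\E\mathbf 1_\Omega\pi_b&=(1+o(1))B_0\varrho\,.\label{mean}
\end{align}
On the other hand, apply Proposition \ref{prop:window}(b),(c) to each cell of $b$ and take a union bound. This gives $\E\mathbf 1_\Omega(\pi_b-B_0\varrho)_+=o(B_0\varrho)$. Together with \eqref{mean}, it implies $\E\mathbf 1_\Omega|\pi_b-B_0\varrho|=o(B_0\varrho)$. We may thus replace every $\pi_b$ in \eqref{prod} by $B_0\varrho$, at the total cost $o(1)$. The resulting product is $\exp(-\pi\sqrt{N_*}\varrho)+o(1)$, which converges to $\exp(-e^{-y}/2)$. \qed

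\end{document}
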